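# The parity of the partition function: exponent 4/5 in every arithmetic progression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every arithmetic progression the partition function $p(n)$ takes each parity for $\gg X^{4/5}/\log X$ integers $n\le X$. The best previous exponent was $3/4$ for the set of all integers and $1/2$ for a general progression. The same bound holds, modulo any prime $\ell$, for the nonzero coefficients of every weakly holomorphic modular form of integer weight and level prime to $\ell$ that has a pole modulo $\ell$.

## 1. Introduction

### Previous results

Parkin and Shanks [PS] conjectured that $p(n)$ is even and odd with density $1/2$ each. It is not known that either parity has positive density. Let $N_{\rm even}(X)$ and $N_{\rm odd}(X)$ count the $n\le X$ for which $p(n)$ is even and odd, respectively.

- Nicolas, Ruzsa and Sárközy [NRS] proved $N_{\rm even}(X)\gg X^{1/2}$ and $N_{\rm odd}(X)\ge X^{1/2-o(1)}$.
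- Bellaïche and Nicolas [BN] proved $N_{\rm even}(X)\gg X^{1/2}\log\log X$.
- Bellaïche, Green and Soundararajan [BGS] proved $N_{\rm odd}(X)\gg X^{1/2}/\log\log X$. Zheng, building on work of Ono and Swaminathan [OS], improved this to $X^{1/2}$.
- The current record is due to Wang [W] (November 2026):
$$\min\{N_{\rm even}(X),N_{\rm odd}(X)\}\gg \frac{X^{3/4}}{\log X\,\log\log X}.$$

Subbarao conjectured that both parities occur infinitely often in every arithmetic progression. This was proved by Ono [O] and Radu [Rad]. To my knowledge, all counts available for a general progression have exponent $1/2$. The number of even values divided by $X^{1/2}$ tends to infinity (Serre, appendix to [NRS]). The number of odd values is $\gg X^{1/2}/\log\log X$, by [Rad] and [BGS, Theorem 1], which improves on Ahlgren [A].

### New results

Define the $s$-coloured partition numbers by $\sum_{n\ge0}p_s(n)x^n=\prod_{m\ge1}(1-x^m)^{-s}$, so that $p_1=p$.

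**Theorem 1.** *Let $s\ge1$ be odd, and let $t\ge1$, $r\in\mathbb Z$ and $\varepsilon\in\{0,1\}$. For all sufficiently large $X$,*
$$\#\{0\le n\le X:\ n\equiv r \ (\mathrm{mod}\ t),\ \ p_s(n)\equiv\varepsilon \ (\mathrm{mod}\ 2)\}\ \gg_{s,t}\ \frac{X^{4/5}}{\log X}.$$
*In particular, $N_{\rm even}(X)$ and $N_{\rm odd}(X)$ are both $\gg X^{4/5}/\log X$.*

This follows from a general theorem. Fix a prime $\ell$ and a valuation ring $\mathcal O$ of $\overline{\mathbb Q}\subset\mathbb C$ whose residue field $\mathbb F$ has characteristic $\ell$. A bar denotes reduction to $\mathbb F$. Put $e(z)=e^{2\pi iz}$.

A *form* means a weakly holomorphic modular form of integer weight on a congruence subgroup, with algebraic Fourier coefficients at $\infty$. It is *integral* if these coefficients lie in $\mathcal O$. For a form $f$ on $\Gamma(N)$ we write $f=\sum_n a_f(n)q^n$ with $q=e(\tau/N)$.

**Theorem 2.** *Let $\ell\nmid N$, and let $f$ be an integral form on $\Gamma(N)$. Suppose that $\overline{a_{f|g_0}(n_0)}\neq0$ for some $g_0\in \mathrm{SL}_2(\mathbb Z)$ and some $n_0<0$. Fix an integer $Q\ge1$, a power $R$ of $\ell$, and an integer $\rho\in n_0(\mathbb Z_\ell^\times)^2$.*

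*Then for all sufficiently large $X$ there are $\gg X^{4/5}/\log X$ pairwise disjoint pairs $\{m,m'\}$ of integers in $[1,X]$ with*
$$m\equiv m' \pmod Q,\qquad m\equiv m'\equiv\rho \pmod R,\qquad \overline{a_f(m)}\ne\overline{a_f(m')}.$$
*The implied constant depends only on the fixed data.*

Thus the reduced coefficients differ from any given periodic sequence in $\gg X^{4/5}/\log X$ places up to $X$. The pole hypothesis cannot be dropped, because $\Delta\equiv\sum_{n\ge0}e((2n+1)^2\tau)\pmod 2$.

The problem of counting the nonzero coefficients of weakly holomorphic forms of integer weight, and of $j=\sum c(n)e(n\tau)$ in particular, is raised in [BGS, Example 3]. Taking $f=j$, $n_0=\rho=-1$ and $R=\ell^3$ in Theorem 2 gives the following.

**Corollary 3.** *For every prime $\ell$ and every $\alpha\in\mathbb Z$, there are $\gg_\ell X^{4/5}/\log X$ positive integers $n\le X$ with $n\equiv-1\pmod{\ell^3}$ and $c(n)\not\equiv\alpha\pmod\ell$. In particular, $c(8n+7)$ takes each parity this often.*

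These results do not give positive density, so the Parkin–Shanks conjecture remains open.

### The method

We start from the key idea of Raum [Rau, Theorem 2.2 and Proposition 3.5], which rests on work of Deligne and Rapoport [DR] and develops an argument of Radu [Rad]. The forms that vanish modulo $\ell$ are stable under a group action, and this action permutes the restrictions of a form to the arithmetic progressions in a square class. So if one such restriction vanishes modulo $\ell$, they all do.

We make this quantitative for progressions whose modulus $B$ is a large power of $\ell$ itself. Multiplying over the orbit, as in Sturm's theorem [St], we show that the orders of vanishing of the restrictions have sum at most $CB^3$. The constant $C$ does not depend on the poles of the form.

We apply this to Hecke translates $T_Pf$, which also appear in Wang's proof. Such a translate has a pole of order about $P$, but it has only boundedly many polar terms. Hence only boundedly many of the $\asymp B$ restrictions have a pole. For every suitable prime $P\asymp B^3$ this produces $\gg B$ nonzero coefficients $a_f(Pn)$ with $n\ll B^2$. In total we obtain $\gg B^4/\log B$ indices of size $O(B^5)$.

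## 2. Preliminaries

For a form $f$ of weight $k$ and a real matrix $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ of positive determinant, put
$$(f|g)(\tau)=(\det g)^{k-1}(c\tau+d)^{-k}f(g\tau).$$
Put $U(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix}$. We quote two facts.

**(A)** *If $f$ is a form and $g\in\mathrm{SL}_2(\mathbb Z)$, then $f|g$ is a form. Every nonzero form has a scalar multiple that is integral with nonzero reduction.*

These are the standard rationality and bounded denominator theorems; see [Sh, Theorem 3.52 and §6.2].

**(B)** *Let $\ell\nmid N$, let $L\ge1$ be a power of $\ell$, and let $f$ be an integral form on $\Gamma(NL)$. If $\gamma\in\Gamma_0(L)$, then $f|\gamma$ is integral, and $\overline{f|\gamma}=0$ if and only if $\bar f=0$.*

This is [DR, Corollaire VII.3.12]; see also [Rau, Theorem 2.2]. The weakly holomorphic case follows from the holomorphic case on multiplying by a power of $\Delta$. For $L=1$ the statement applies to every $\gamma\in\mathrm{SL}_2(\mathbb Z)$.

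Until §8 we fix $N$ prime to $\ell$, and we put $q=e(\tau/N)$ and $G=\mathrm{SL}_2(\mathbb Z/N\mathbb Z)$. The group $G$ acts on forms on $\Gamma(N)$. Let $\operatorname{ord}$ be the $q$-adic valuation on $\mathbb F((q))$. Inside this field we write $\Delta$ and $j$ for $\bar\Delta$ and $\bar j$.

An integral form of weight $0$ and level $1$ is a polynomial in $j$ over $\mathcal O$, of degree equal to the order of its pole in $e(\tau)$. Put
$$H=\Delta^{1-\ell}\in\mathbb F((q)).$$
Then $H\in\mathbb F[j]$. Indeed, for $\ell\ge5$ it is the reduction of $E_{\ell-1}^{12}/\Delta^{\ell-1}$, because $E_{\ell-1}\equiv1 \pmod \ell$. For $\ell\le3$ we have $E_4\equiv1\pmod\ell$, so $\Delta^{-1}=j$.

Let $\mathcal I$ be the integral closure of $\mathbb F[j]$ in $\mathbb F((q))$. For integers $w\ge0$ put
$$\mathcal I(w)=H^{-w}\mathcal I .$$
These $\mathbb F[j]$-modules have the following properties.

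- **(I1)** $\mathcal I(w)\subset\mathcal I(w+1)$ and $\mathcal I(w)\,\mathcal I(w')\subset\mathcal I(w+w')$.
- **(I2)** $\Delta^{-1}\in\mathcal I(0)$ and $\Delta\in\mathcal I(1)$.
- **(I3)** If $x\in\mathbb F((q))$ and $x^{12}\in\mathcal I(12w)$, then $x\in\mathcal I(w)$.
- **(I4)** If $0\ne x\in\mathcal I(w)\cap\mathbb F(j)$, then $\operatorname{ord}x\le N(\ell-1)w$.

Properties (I1) and (I3) are immediate. Property (I2) follows from $(\Delta^{-1})^{\ell-1}=H$ and $H\Delta=(\Delta^{-1})^{\ell-2}$. For (I4), the ring $\mathbb F[j]$ is integrally closed, so $H^wx$ is a nonzero polynomial in $j$. Hence $\operatorname{ord}(H^wx)\le0$, while $\operatorname{ord}H=-N(\ell-1)$.

## 3. The orbit of an arithmetic progression

From now on $B$ denotes an element of $\{\ell,\ell^2,\ell^3,\dots\}$. For a series $f=\sum a_f(n)q^n$ and $\beta\in\mathbb Z/B\mathbb Z$, put
$$f_\beta=\sum_{n\equiv\beta\ (\mathrm{mod}\ B)}a_f(n)q^n .$$

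**Lemma 4.** *Let $f$ be a form on $\Gamma(N)$. Then $f_\beta$ is a form of the same weight on $\Gamma(NB^2)$, and it is holomorphic at all cusps if $f$ is. For $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_0(B^2)$ we have*
$$f_\beta|\gamma=(f|\gamma)_{a^2\beta}.\tag{1}$$

*Proof.* By orthogonality of characters,
$$f_\beta=\frac1B\sum_{x \bmod B}e(-\beta x/B)\,f|U(Nx/B).\tag{2}$$
Rational translations preserve holomorphy on the upper half plane, and also meromorphy or holomorphy at the cusps.

Let $z=Nx/B$ with $x\in\mathbb Z$. Then
$$U(z)\,\gamma\,U(-d^2z)=\begin{pmatrix}a+cz& b-bcdz-cd^2z^2\\ c& d-cd^2z\end{pmatrix}.$$
Since $B^2\mid c$, both $cz$ and $cz^2$ lie in $N\mathbb Z$. So this matrix lies in $\mathrm{SL}_2(\mathbb Z)$ and is congruent to $\gamma$ modulo $N$. Therefore
$$f|U(z)\gamma=(f|\gamma)|U(d^2z).$$
Apply $\gamma$ to (2) and substitute $x\equiv a^2y \pmod B$. Since $ad\equiv1\pmod B$, we obtain (1). Invariance under $\Gamma(NB^2)$ is a special case of (1). ∎

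## 4. From level $\ell^a$ to level one

The first assertion below is proved by Serre's trace argument [Se, §3]. The second bounds the resulting denominator.

**Lemma 5.** *Let $L>1$ be a power of $\ell$, and let $y$ be an integral form of weight $0$ on $\Gamma_0(L)$.*

1. *We have $\bar y\in\mathbb F[j,H^{-1}]$.*
2. *If $\kappa\ge0$ is an integer and $\Delta^\kappa y$ is holomorphic at all cusps, then $H^{2\kappa L}\bar y\in\mathbb F[j]$.*

*Proof.* Let $\mathcal R$ be a set of representatives for $\Gamma_0(L)\backslash\mathrm{SL}_2(\mathbb Z)$ containing the identity. Then $|\mathcal R|=L(1+1/\ell)\le2L$.

(1) The function $\phi(\tau)=\Delta(\tau)/\Delta(L\tau)$ is an integral form of weight $0$ on $\Gamma_0(L)$. Its reduction is $\Delta^{1-L}=H^{(L-1)/(\ell-1)}$.

Let $g\in\mathcal R\setminus\{1\}$ have lower left entry $c$. Write
$$\begin{pmatrix}L&0\\0&1\end{pmatrix}g=g'\begin{pmatrix}A&x\\0&D\end{pmatrix}$$
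with $g'\in\mathrm{SL}_2(\mathbb Z)$, $x\in\mathbb Z$, $A=\gcd(c,L)$ and $D=L/A$. Then $\ell\mid D$, and
$$\phi|g=D^{12}\,\frac{\Delta(\tau)}{\Delta((A\tau+x)/D)}.$$
Thus $\phi|g$ is $\ell$ times a series with coefficients in $\mathcal O$.

By (A), for large $m$ all the forms $(y\phi^m)|g$ with $g\ne1$ are integral with zero reduction. The trace $\sum_{g\in\mathcal R}(y\phi^m)|g$ is then an integral form of weight $0$ and level $1$, with reduction $\bar y\bar\phi^m$. Hence $\bar y\bar\phi^m\in\mathbb F[j]$.

(2) For $g\in\mathcal R$, let $c_g=1$ if $y|g$ is integral. Otherwise use (A) to choose $c_g$ such that $c_g\,y|g$ is integral with nonzero reduction; necessarily $c_g\in\mathcal O$. Put
$$\Phi(Y)=\prod_{g\in\mathcal R}c_g\,(Y-y|g).$$
Each factor is integral with nonzero reduction, so $\bar\Phi\ne0$.

The coefficients of $\Phi$ are integral forms of weight $0$ and level $1$. Each $y|g$ is $O(|e(\tau)|^{-\kappa})$ at $\infty$. So these coefficients are polynomials in $j$ of degree at most $2\kappa L$.

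Now $\bar y\in\mathbb F(j)$ is a root of $\bar\Phi\in\mathbb F[j][Y]$. Its denominator in lowest terms divides the leading coefficient of $\bar\Phi$, and so has degree at most $2\kappa L$. By (1), every irreducible factor of this denominator divides $H$. Hence the denominator divides $H^{2\kappa L}$. ∎

## 5. A denominator bound independent of the poles

**Lemma 6.** *For each $k\in\mathbb Z$ there is an integer $C_0\ge1$ such that*
$$\bar f_\beta\in\mathcal I(C_0B^2)$$
*for every integral form $f$ of weight $k$ on $\Gamma(N)$, every $B$, and every $\beta\in\mathbb Z/B\mathbb Z$.*

The constant $C_0$ does not depend on $f$. The reason is that in characteristic $\ell$ the map $f\mapsto f_\beta$ is a differential operator.

*Proof.* For $i\ge0$ define the divided derivative $D_i$ on $\mathbb F((q))$ by
$$D_i\Big(\sum a_nq^n\Big)=\sum\binom ni a_nq^n,\qquad\text{where } (1+z)^n=\sum_{i\ge0}\binom ni z^i\quad(n\in\mathbb Z).$$
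These operators are familiar from Katz's theory of $\ell$-adic modular forms. The identity $(1+z)^{m+n}=(1+z)^m(1+z)^n$ gives the Leibniz rule
$$D_i(xy)=\sum_{r=0}^iD_r(x)\,D_{i-r}(y).\tag{3}$$

Since $(1+z)^B\equiv1+z^B\pmod\ell$, the functions $n\mapsto\binom ni\bmod\ell$ with $0\le i<B$ have period $B$. Their values at $n=0,\dots,B-1$ form a unitriangular matrix. So they form a basis of the functions $\mathbb Z/B\mathbb Z\to\mathbb F$, and we obtain:

> $(*)$ The operators $D_0,\dots,D_{B-1}$ have the same $\mathbb F$-span as the projections $x\mapsto x_\beta$, for $\beta\in\mathbb Z/B\mathbb Z$.

For an integer $C\ge0$, call $x\in\mathbb F((q))$ *$C$-tame* if
$$D_ix\in\mathcal I\big(C(i^2+1)\big)\qquad\text{for all } i\ge0 .$$
Call $x$ *tame* if it is $C$-tame for some $C$. The $C$-tame series form a vector space. By (3), the product of a $C$-tame series and a $C'$-tame series is $(C+C')$-tame.

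Let $\mathcal M$ be the $\mathbb F[j]$-module of reductions of integral forms of weight $k$ on $\Gamma(N)$. We will find one constant $C_0$ such that every element of $\mathcal M$ is $C_0$-tame. This proves the lemma by $(*)$, because $i^2+1\le B^2$ for $i<B$.

**Step 1. Reductions of holomorphic forms are tame.** Let $h$ be an integral form of weight $\kappa\ge0$ on $\Gamma(N)$, holomorphic at all cusps. Consider the weight $0$ forms
$$y_{g,\beta}=\big((h|g)_\beta\big)^{12}\Delta^{-\kappa},\qquad (g,\beta)\in G\times\mathbb Z/B\mathbb Z .$$
They are integral by (B), and $\Gamma_0(B^2)$ permutes this family by Lemma 4. So their $r$-th elementary symmetric function $\sigma_r$ is an integral form of weight $0$ on $\Gamma_0(B^2)$. Moreover, $\Delta^{\kappa r}\sigma_r$ is holomorphic at all cusps. Lemma 5 gives
$$H^{2\kappa rB^2}\bar\sigma_r\in\mathbb F[j].$$
Hence the monic polynomial $\prod_{g,\beta}(Y-H^{2\kappa B^2}\bar y_{g,\beta})$ has coefficients in $\mathbb F[j]$, and so $\bar y_{1,\beta}\in\mathcal I(2\kappa B^2)$.

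By (I1) and (I2), $(\bar h_\beta)^{12}\in\mathcal I(2\kappa B^2+\kappa)\subset\mathcal I(12\kappa B^2)$. By (I3),
$$\bar h_\beta\in\mathcal I(\kappa B^2).$$
Given $i\ge0$, take the least $B>i$. Then $B^2\le\ell^2(i^2+1)$, and $(*)$ shows that $\bar h$ is $\kappa\ell^2$-tame.

**Step 2. The reduction of every integral form on $\Gamma(N)$ is tame.** Every such form is $h\Delta^{-m}$ with $h$ as in Step 1 and $m\ge0$. So it suffices to treat $\Delta^{-1}$.

By Step 1, $\Delta$ is $C$-tame for some $C$. Thus $D_r\Delta\in\mathcal I(2Cr^2)$ for $r\ge1$. Applying (3) to $\Delta\cdot\Delta^{-1}=1$ gives, for $i\ge1$,
$$D_i(\Delta^{-1})=-\Delta^{-1}\sum_{r=1}^iD_r(\Delta)\,D_{i-r}(\Delta^{-1}).$$
We have $\Delta^{-1}\in\mathcal I(0)$ and $r^2+(i-r)^2\le i^2$. Induction now gives $D_i(\Delta^{-1})\in\mathcal I(2Ci^2)$ for all $i\ge0$.

**Step 3. All polynomials in $j$ are tame with one constant.** By (3) and the inequality $r^2+(i-r)^2\le i^2$, the set
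$$\mathcal A_C=\{x\in\mathbb F((q)):\ D_ix\in\mathcal I(Ci^2)\text{ for all }i\ge0\}$$
is an $\mathbb F$-algebra. By Step 2 the series $j$ is tame, and $D_0j=j\in\mathcal I(0)$. So $j\in\mathcal A_{C'}$ for some $C'$. It follows that $\mathbb F[j]\subset\mathcal A_{C'}$. In particular, every element of $\mathbb F[j]$ is $C'$-tame.

**Step 4. The module $\mathcal M$ is finitely generated.** Let $f$ be an integral form of weight $k$ on $\Gamma(N)$. By (B), the monic polynomial
$$\prod_{g\in G}\big(Y-(f|g)^{12}\Delta^{-k}\big)$$
has coefficients in $\mathcal O[j]$. So $\bar f^{12}\Delta^{-k}\in\mathcal I$. By (I1)–(I3), $\mathcal M\subset\mathcal I(|k|)$.

The function field of $X(N)$ has degree at most $|G|$ over $\mathbb C(j)$. So any $|G|+1$ integral forms $f_0,\dots,f_{|G|}$ of weight $k$ on $\Gamma(N)$ satisfy a nontrivial finite relation $\sum_{i,r}c_{i,r}\,j^if_r=0$. This is a linear system in the $c_{i,r}$ with algebraic coefficients. We may therefore take all $c_{i,r}$ in $\mathcal O$, with at least one of them a unit. Reducing the relation shows that $\mathcal M$ spans a finite-dimensional vector space over $\mathbb F(j)$.

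Consequently $H^{|k|}\mathcal M$ lies in the integral closure of $\mathbb F[j]$ in a finite extension of $\mathbb F(j)$. That closure is a finite $\mathbb F[j]$-module by Noether's finiteness theorem [E, Corollary 13.13]. Hence $\mathcal M$ is finitely generated.

To finish, choose finitely many generators of $\mathcal M$. By Step 2 they are all $C''$-tame for some $C''\ge1$. By Step 3, every element of $\mathcal M$ is $(C'+C'')$-tame. ∎

## 6. The orbit inequality

A *square class* modulo $B$ is a set of the form $\{u^2\beta_0:u\in(\mathbb Z/B\mathbb Z)^\times\}$, where $\beta_0\in\mathbb Z/B\mathbb Z$.

**Proposition 7.** *For each $k\in\mathbb Z$ there is a constant $C_1>0$ with the following property. Let $F$ be any integral form of weight $k$ on $\Gamma(N)$, and let $\Omega$ be a square class modulo any $B$. Suppose that one of the series*
$$\overline{(F|g)_\beta},\qquad (g,\beta)\in G\times\Omega,$$
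*is nonzero. Then all of them are nonzero, and*
$$\sum_{g\in G}\ \sum_{\beta\in\Omega}\operatorname{ord}\overline{(F|g)_\beta}\ \le\ C_1B^3.\tag{4}$$

*Proof.* The forms $(F|g)_\beta$ are integral by (B). By Lemma 4, an element $\gamma\in\Gamma_0(B^2)$ with upper left entry $a$ sends the form with index $(g,\beta)$ to the form with index $(g\gamma,a^2\beta)$.

This action on $G\times\Omega$ is transitive, because $\mathrm{SL}_2(\mathbb Z)$ surjects onto $G\times\mathrm{SL}_2(\mathbb Z/B^2\mathbb Z)$. By (B) with $L=B^2$, all the reductions are nonzero.

Put $M=|G|\,|\Omega|\le|G|B$ and
$$y=\prod_{(g,\beta)\in G\times\Omega}\Big(\big((F|g)_\beta\big)^{12}\Delta^{-k}\Big).$$
This is an integral form of weight $0$ on $\Gamma_0(B^2)$, and $\bar y\ne0$. Lemma 5(1) gives $\bar y\in\mathbb F(j)$. Lemma 6, with (I1) and (I2), gives
$$\bar y\in\mathcal I\big(M(12C_0B^2+|k|)\big).$$
Let $\Sigma$ be the left side of (4). By (I4),
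$$12\Sigma-kNM=\operatorname{ord}\bar y\le N(\ell-1)M\,(12C_0B^2+|k|).$$
Since $M\le|G|B$, this proves (4). ∎

*Remark.* The exponent $3$ in (4) cannot be lowered in general. Take $\ell=2$, $N=1$, $F=\Delta$ and $B\ge8$, and let $\Omega$ be the square class of $1$. The orders are then $B/8$ distinct odd squares, so their sum is $\gg B^3$.

## 7. Proof of Theorem 2

Let $k$ be the weight of $f$.

**Hecke operators.** Let $P\equiv1\pmod N$ be prime. Consider the set of integer matrices of determinant $P$ that are congruent to the identity modulo $N$. Its orbits under left multiplication by $\Gamma(N)$ are represented by
$$\begin{pmatrix}P&0\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&Nx\\0&P\end{pmatrix}\quad(0\le x<P).$$
Summing $f|\alpha$ over these representatives gives a form of weight $k$ on $\Gamma(N)$,
$$T_Pf=\sum_n\big(a_f(Pn)+P^{k-1}a_f(n/P)\big)q^n .$$
Here coefficients at non-integers are zero. This form is integral if $P\ne\ell$. The set of matrices and the group $\Gamma(N)$ are stable under conjugation by $\mathrm{SL}_2(\mathbb Z)$. Hence $(T_Pf)|g=T_P(f|g)$ for all $g\in G$.

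**Setup.** Let $\ell^v$ be the exact power of $\ell$ dividing $n_0$. Replacing $R$ and $Q$ by suitable multiples only strengthens the conclusion. So we may assume $\ell^{v+3}\mid R$ and $NR\mid Q$. Since $1+\ell^3\mathbb Z_\ell\subset(\mathbb Z_\ell^\times)^2$:

- every integer congruent to $\rho$ modulo $R$ lies in $n_0(\mathbb Z_\ell^\times)^2$;
- every prime $P\equiv1\pmod Q$ lies in $(\mathbb Z_\ell^\times)^2$.

Write $a_g(n)=a_{f|g}(n)$. Choose an integer $h\ge1$ such that $a_g(n)=0$ for all $g\in G$ and all $n<-h$. With $C_1$ from Proposition 7, put
$$C_2=C_1+4h^2|G|,\qquad K=2RC_2 .$$
Let $B$ be a power of $\ell$ with $B>\max(K,12hR)$. Let $\Omega$ be the square class of $n_0$ modulo $B$. It does not contain $0$, because $B>\ell^v$.

**One pair of primes.** Let $P\ne P'$ be primes in $(B^3,2B^3]$, both congruent to $1$ modulo $Q$. Put
$$F=T_Pf-T_{P'}f .$$
The coefficient of $q^n$ in $F|g$ is
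$$a_g(Pn)-a_g(P'n)+P^{k-1}a_g(n/P)-P'^{\,k-1}a_g(n/P').\tag{5}$$

For $n<0$ the first two terms vanish, because $P,P'>h$. So each $F|g$ has at most $2h$ terms with negative exponent, and each such exponent is at least $-2hB^3$.

Since $P'\nmid Pn_0$, the coefficient of $q^{Pn_0}$ in $F|g_0$ is $P^{k-1}a_{g_0}(n_0)$. This is a unit of $\mathcal O$. Also, $Pn_0 \bmod B$ lies in $\Omega$. Thus Proposition 7 applies to $F$: the integers
$$\nu(g,\beta)=\operatorname{ord}\overline{(F|g)_\beta},\qquad(g,\beta)\in G\times\Omega,$$
are all defined, and their sum is at most $C_1B^3$.

We have $\nu(g,\beta)\equiv\beta\pmod B$. So these integers are nonzero, and for fixed $g$ they are distinct. For each $g$, at most $2h$ of them are negative, and the negative ones have sum at least $-4h^2B^3$. Therefore
$$\sum_{(g,\beta):\ \nu(g,\beta)>0}\nu(g,\beta)\le C_2B^3.\tag{6}$$

There are $B/R$ classes $\beta$ modulo $B$ with $\beta\equiv\rho\pmod R$, and all of them lie in $\Omega$. At most $2h$ of them have $\nu(1,\beta)<0$. By (6), at most $B/(2R)$ of them have $\nu(1,\beta)>KB^2$. So there are at least
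$$\frac B{2R}-2h\ \ge\ \frac B{3R}$$
integers $n$ such that
$$1\le n\le KB^2,\qquad n\equiv\rho\pmod R,\qquad \overline{a_F(n)}\ne0 .$$

For these $n$ we have $n<B^3<\min(P,P')$. Hence the last two terms of (5) vanish, and
$$\overline{a_f(Pn)}\ne\overline{a_f(P'n)} .$$
Moreover $Pn\equiv P'n\equiv n\pmod Q$, and $R\mid Q$. So $\{Pn,P'n\}$ is a pair of the required kind, and it lies in $[1,2KB^5]$.

**All pairs of primes.** By the prime number theorem for the fixed modulus $Q$, for large $B$ the interval $(B^3,2B^3]$ contains $\gg B^3/\log B$ primes congruent to $1$ modulo $Q$. Split them into disjoint pairs $\{P,P'\}$, discarding at most one prime, and apply the argument above to each pair.

Each resulting integer $Pn$ determines $P$ and $n$, because $n<P$ makes $P$ its largest prime factor. The same holds for $P'n$. So the resulting pairs are pairwise disjoint. There are $\gg B^4/\log B$ of them, all contained in $[1,2KB^5]$.

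Given large $X$, take $B$ to be the largest power of $\ell$ with $2KB^5\le X$. Then $B\asymp X^{1/5}$, and Theorem 2 follows. ∎

## 8. Proof of Theorem 1

Take $\ell=2$, and write $t=2^wu$ with $u$ odd.

**A form that records the progression modulo $u$.** The form $\eta^8$ has weight $4$. It transforms under $\mathrm{SL}_2(\mathbb Z)$ by a cubic character that is trivial on $\Gamma(3)$ and on $S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. Put
$$f_0=\eta^{-8s}=\sum_{m\equiv-s\ (\mathrm{mod}\ 3)}b(m)\,e(m\tau/3),\qquad b(m)\in\mathbb Z .$$
Since $(1-x)^8\equiv1-x^8\pmod2$,
$$f_0\equiv\sum_{n\ge0}p_s(n)\,e\big((24n-s)\tau/3\big)\pmod 2 .$$

Put $m_0=24r-s$ and
$$f=\frac1u\sum_{x=0}^{u-1}e\Big(-\frac{xm_0}{3u}\Big)\,f_0|U(x/u)=\sum_{m\equiv m_0\ (\mathrm{mod}\ 3u)}b(m)\,e(m\tau/3).\tag{7}$$
Conjugation by $U(x/u)$ maps $\Gamma(3u^2)$ into $\Gamma(3)$. So $f$ is a form of weight $-4s$ on $\Gamma(N)$, where $N=3u^2$ is odd. Its coefficients are rational integers.

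The congruence $24n-s\equiv m_0\pmod{3u}$ is equivalent to $n\equiv r\pmod u$. With $q=e(\tau/N)$ we therefore have
$$f\equiv\sum_{\substack{n\ge0\\ n\equiv r\ (\mathrm{mod}\ u)}}p_s(n)\,q^{u^2(24n-s)}\pmod2.\tag{8}$$

**The pole.** Write $x/u=x'/d$ in lowest terms with $d\ge1$. Choose $g\in\mathrm{SL}_2(\mathbb Z)$ with first column $(x',d)^{\mathsf T}$. The first column of $U(x/u)S$ is $(x'/d,1)^{\mathsf T}$, so
$$U(x/u)\,S=g\begin{pmatrix}1/d&y\\0&d\end{pmatrix}\qquad\text{for some }y\in\mathbb Q .$$
Hence $f_0|U(x/u)S$ is a constant multiple of $f_0(\tau/d^2+y/d)$. Its expansion in $q$ begins with the exponent $-su^2/d^2$.

In (7) we have $d>1$ unless $x=0$, and $f_0|S=f_0$. So the coefficient of $q^{-su^2}$ in $f|S$ is $1/u$, which is a unit of $\mathcal O$.

**Conclusion.** Apply Theorem 2 with
$$g_0=S,\qquad n_0=-su^2,\qquad \rho=u^2m_0,\qquad R=2^{w+3},\qquad Q=24u^3 .$$
This is allowed because $s$ is odd, so that
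$$\rho/n_0=1-24r/s\in1+8\mathbb Z_2=(\mathbb Z_2^\times)^2 .$$
We obtain $\gg X^{4/5}/\log X$ disjoint pairs $\{m,m'\}$ in $[1,X]$. Label each pair so that $a_f(m)$ is odd and $a_f(m')$ is even.

By (8), $m=u^2(24n-s)$ with $n\equiv r\pmod u$ and $p_s(n)$ odd. Since $m'>0$ and $m'\equiv m\pmod{24u^3}$, we also have $m'=u^2(24n'-s)$ with $n'>0$ and $n'\equiv r\pmod u$. By (8) again, $p_s(n')$ is even.

Finally, $m\equiv m'\equiv\rho\pmod{2^{w+3}}$ gives $n\equiv n'\equiv r\pmod{2^w}$. Thus $n\equiv n'\equiv r\pmod t$. Both $n$ and $n'$ are at most $(X+s)/24$, which is at most $X$ for large $X$. Distinct pairs give distinct values of $n$ and distinct values of $n'$. This proves Theorem 1 for both parities. ∎
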